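\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}\par\smallskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}{Claim}

\begin{document}
\title{Transience of random walks in random environments\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
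\maketitle

\begin{abstract}
We prove that there is a universal $d_0$ such that every random walk in an i.i.d.\ elliptic environment with bounded jumps on $\Z^d$, $d\ge d_0$, is transient. No symmetry, uniform ellipticity or smallness of the disorder is assumed, and $d_0$ depends neither on the law nor on the range of the jumps. This answers a question of Kalikow in high dimensions. The main ingredient is a restart inequality: the annealed walk can imitate an independent copy of itself, with a loss in probability that is polynomial in $d$ at typical scales, however large. We deduce from it that the expected number of sites visited before leaving a box of radius $R$ is at most $R^{C\log d}$, and we show that a recurrent walk cannot have so thin a range.

\smallskip\noindent{\it Keywords:} random walk, random environment, bounded jumps, transience, high dimensions, range
\end{abstract}

\section{Introduction}

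Two basic questions about random walks in i.i.d.\ random environments (RWRE) go back to Kalikow \cite{Kal}. The first is whether transience in a fixed direction obeys a 0-1 law. It was answered in the plane by Zerner and Merkl \cite{ZM,Zer}, for planar walks with bounded jumps by Slonim \cite{Slo}, and recently for nearest-neighbor walks in all dimensions in \cite{OA1}; see also \cite{OA2} for ballisticity. The second is whether the walk is always transient when $d\ge3$. The difficulty there lies with walks that are not transient in any direction. Transience has been proved for balanced environments \cite{GZ}, for small isotropic perturbations of simple random walk \cite{BK,BZ}, and for Dirichlet environments \cite{Sab}. Each of these proofs uses a martingale, a small parameter or an exact time reversal. The recent results on once-reinforced walks in high dimensions \cite{EK,CT} are perturbative as well. To our knowledge, there was no dimension in which transience was known for every elliptic law.

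In this paper we prove it for all $d\ge d_0$, where $d_0$ is a universal constant. We work with the bounded-jump model of \cite{Slo}. Since $d_0$ is fixed before the law is chosen, the dimension gives no small parameter on the scale of the lattice. The walk may, for example, behave like Sinai's one-dimensional walk for an arbitrarily long time. Our argument therefore starts at a large scale about which nothing is assumed. We do not compute $d_0$, and the dimensions $3\le d<d_0$ remain open.

The model is defined below. Section \ref{sec:restart} states and proves the restart inequality. Section \ref{sec:trans} uses it to bound the range and to prove transience (Theorem \ref{thm:main}); it needs from Section \ref{sec:restart} only the preliminaries and the statement of Theorem \ref{thm:restart}. Two auxiliary lemmas are proved in the appendix.

\subsection{Model}

An environment $\omega$ assigns to each $x\in\Z^d$ a probability vector $\omega(x,\cdot)$ on $\Z^d$, called the \emph{row} at $x$. The quenched law $P^x_\omega$ is the law of the Markov chain $X$ started at $x$ with these transition probabilities. We write $P$ and $E$ for the annealed law and expectation, with $X_0=0$. Our assumptions are those of \cite{Slo}.
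\begin{enumerate}[(C1)]
\item The vectors $\omega(x,x+\cdot)$, $x\in\Z^d$, are i.i.d.
\item Almost surely there is a unique infinite communicating class, and every site leads to it.
\item The lengths of the jumps are bounded by a deterministic constant.
\end{enumerate}
They hold for every i.i.d.\ nearest-neighbor environment with positive transition probabilities. We use (C2) only through the following consequence, proved in \cite[Appendix A]{Slo}: for each $\ell\ne0$ and $t>0$, the walk almost surely leaves the slab $\{|\ell\cdot x|<t\}$.

Throughout, $C$ and $c$ are positive \emph{universal} constants that may change from line to line, and $d$ exceeds a universal constant chosen after all of them. Constants depending on the law are written $C'$.

\section{Restarting the Annealed Walk}\label{sec:restart}

\subsection{Preliminaries}

Let $(\F_j)$ be the filtration of $X$ alone. Write $X[s,t]$ for a segment of the path and $X_{<j}=\{X_0,\dots,X_{j-1}\}$. A \emph{fresh walk} is a walk in an independent environment $\omega'$. The quenched probability of $X[0,j]$ involves only the rows on $X_{<j}$. Hence, if $F\ge0$ depends on the environment only through the rows off $X_{<j}$,
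\begin{equation}\label{eq:transfer}
E\,F(X[0,j],\omega)=E\,F(X[0,j],\omega').
\end{equation}
The \emph{contact index} of a path $\eta$ is $J(\eta)=\min\{j:X_j\in\eta\}$. A path with contact index $j$ avoids $X_{<j}$, so \eqref{eq:transfer} applies to it. We also use Doob's inequality in the form
\begin{equation}\label{eq:doob}
E\max_j M_j\one\{\alpha\le M_j\le \alpha e^{B}\}\le(1+B)\,EM_0
\end{equation}
for nonnegative martingales $M$.

\paragraph{Scales.} Let $r_0\ge d$ be an integer bounding the jumps, and let $\B$ be the Euclidean ball of radius $r_0$. For a path $\pi$ put $\ext_\ell(\pi)=\max_t|\ell\cdot(\pi_t-\pi_0)|$. Distances and diameters are in the supremum norm unless stated otherwise. Let $R_a=100^aR_0$ and $\Box_a=[-R_a,R_a]^d$. Let $\tau_a$ be the time at which the walk first reaches distance $R_a$ from its start, and put $X^a=X[0,\tau_a]$. By compactness of the sphere we can choose the integer $R_0$ so that
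\begin{equation}\label{eq:R0}
P(\ext_\ell(X^0)\ge10^6d\,r_0)\ge3/4\quad\text{for every unit vector }\ell.
\end{equation}
A \emph{grid} is a nested family of partitions of $\Z^d$ into cubes of sides $R_a$, $a\ge0$. Grids are random, translation invariant in law, and independent of everything else.

We attach three quantities to a scale $a\ge0$. First, suppose the walk from $x$ leaves its cube of side $R_a$ at $y$. Let $p(z,y)$ be the quenched probability of this exit from $z$, and let $f(y)=\sum_zp(z,y)$, summed over the cube. The \emph{basin size} is $S_a=f(y)/p(x,y)$. Thus $1/S_a$ is the posterior probability of a uniformly chosen starting point, given $\omega$, the cube and $y$. For $a\le b$ the start and the two exits form a Markov chain, so $E[S_a/S_b]\le1$. Also $0\le E\log S_a\le d\log R_a$.

Second, the \emph{weight} of a finite set $A$ is
\[
W_a(A)=E|A-X^a|=\sum_zP(z+X^a\text{ meets }A).
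\]
When $A$ is random, the expectation is over an independent copy of $X^a$.

Third, let $U_a=\{\ell:P(\ext_\ell(X^a)\ge1)<1/(10d)\}$, and let $1/V_a$ be the supremum of $|\det(\ell_1,\dots,\ell_d)|$ over $\ell_i\in U_a$. Choose $\ell_i\in U_a$ attaining half the supremum, and put $K_a=\{x:|\ell_i\cdot x|\le1\text{ for all }i\}$. Every element of $U_a$ has coefficients at most $2$ in this basis. Writing $h_K(\ell)=\max_{x\in K}\ell\cdot x$, we obtain, for $a\le b$ and all $\ell$,
\begin{equation}\label{eq:Ka}
\begin{gathered}
P(X^a\subset K_a)\ge\tfrac9{10},\qquad P\big(\ext_\ell(X^a)\ge h_{K_a}(\ell)/(4d)\big)\ge\tfrac1{10d},\\
K_a\subset2dK_b,\qquad K_a\subset6d\,\Box_a,\qquad 2^dV_a\le\vol K_a\le2^{d+1}V_a.
\end{gathered}
\end{equation}

Now put $\Phi(a)=E\log S_a+E\log W_a(X^a)+\log(V_a/V_0)$ for $a\ge0$, and $\Phi(a)=0$ for $a<0$. Each term is nondecreasing, and $\Phi(a)\le Cda+C'$. Define
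\[
\beta(a)=d+\sup_{k\ge1}\frac{\Phi(a+k)-\Phi(a-k)}k .
\]
Then $\beta(a')\le(1+|a-a'|)\beta(a)$. By the Hardy--Littlewood maximal inequality, $\beta(a)\le Cd$ for infinitely many $a$. The law of the environment enters our estimates only through $\beta$. The following comparison is proved in Appendix \ref{app}.

\begin{lem}\label{lem:basin}
Let $0\le a\le b$, let $\Lambda\ge\max(\beta(a),b-a)$ be an integer, and let $u>0$. Then $P(W_b(X^b)\ge u,\ S_a\le ue^{-\Lambda^5})\le1/\Lambda$.
\end{lem}

\paragraph{Bodies.} A \emph{body} is a compact convex symmetric set $K\supset\B$. It defines a norm, and hence $K$-distances and $K$-diameters. The \emph{$K$-tiles} are the Voronoi cells of a fixed maximal $1$-separated set for this norm. Each lies in a translate of $K$, and a translate of $tK$ meets at most $(2t+3)^d$ of them. The \emph{size} $|\pi|_K$ is the least number of translates of $K$ covering $\pi$. We say that $K$ \emph{fits} $(a,\Theta)$ if
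\[
P(X^{a-D}\subset\delta K)\ge1-\delta\quad\text{whenever }\delta\le1/e\text{ and }\Theta\log^3(1/\delta)\le D\le a.
\]
A measure $m$ on times is \emph{$K$-diffuse} if $m\{t:X_t\in z+\delta K\}\le\delta$ for all $z$ and all $\delta$ with $\delta K\supset\B$. A segment that moves by at least $1$ in the $K$-norm carries a $K$-diffuse measure of mass $1/4$. To get it, take a functional of dual norm one that increases by $1$ along the segment, and its first passage over a uniform level. We call this the \emph{crossing measure} of the segment.

\subsection{The restart inequality}

Fix integers $0\le a\le b$ and $\Theta\ge\max(\beta(a),b-a)$, and a body $K\subset\Box_b$ that fits $(a,\Theta)$. A \emph{trial} consists of the following data.
\begin{itemize}
\item A stopping time $\sigma$ and a deterministic set $Z$.
\item Countably many $\F_\sigma$-measurable \emph{classes} $\T_y$ of finite paths of diameter at most $R_b$. Each class is closed under taking final segments. For any path and any time, at most $\Theta$ classes contain a segment of the path that includes that time.
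\item Adapted sets $\Y_s$ of indices $y$, for $s\ge\sigma$, which decrease in $s$ and are empty after $\tau_b$. We say the trial is \emph{on} while $\Y_s\neq\emptyset$.
\item A $K$-diffuse measure $m$ of mass at most $1$ on $\{t\ge\sigma:X_t\in Z\}$. It may depend on the whole path $X$.
\end{itemize}
A \emph{success} is a triple of times $\sigma\le s\le j\le j'$ such that $X[s,j]$ has $K$-diameter at most $1$ and $X[j,j']\in\T_y$ for some $y\in\Y_s$.

Let $\varphi_s(x)$ be the probability, given $\F_s$, that a fresh walk from $x$ has an initial segment with three properties: it lies in $\T_y$ for some $y\in\Y_s$; it avoids $X_{<\sigma}$; and it leaves $x+K/2$ or reaches distance $R_{a-\Theta}$ from $x$.

\begin{thm}\label{thm:restart}
There is a random path $\Xi\subset K$ from $0$ to a point $\xi$, independent of $X$, whose law depends only on $a,b,\Theta,K$ and the environment law, with the following property. Consider a countable family of trials such that each translate of $3K$ meets at most $e^\Theta$ of their sets $Z$. Suppose that in each trial
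\begin{equation}\label{eq:hyp}
E\big[\one\{X_t+\Xi\text{ avoids }X_{<\sigma}\}\,\varphi_t(X_t+\xi)\,\big|\,X\big]\ge1/\Theta\quad\text{for all $t$ in the support of $m$.}
\end{equation}
Let $Q<\infty$ be the expected total mass of the measures $m$.
\begin{enumerate}[(i)]
\item We have $Q\le\Theta^{C}\,E\#\{\text{trials with a success}\}+e^{-\Theta}$.
\item Suppose also that $\Theta\ge e^d$, that $\sigma=0$, and that $\T_y$ and $\Y_s$ are the same for all trials. Suppose there is one trial for each tile of a body $K_*\supset K$, with $Z$ the $3K_*$-neighborhood of the tile. Divide time by stopping times into windows, and assume that all windows and all paths in the classes have $K_*$-size at most $\Theta$. Then (i) holds with the number of trials replaced by the number of windows containing the time $j$ of a success.
\end{enumerate}
The path $\Xi$ is a concatenation of pieces. Each is an initial segment of a copy of some $X^{a'}$, $0\le a'<a$, conditioned on an event of probability at least $1/2$. For every $D$, at most $D$ pieces have $a'\ge a-D$.
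\end{thm}

We call $\Xi$ the \emph{prefix}. In most applications \eqref{eq:hyp} holds for every path in $K$, and the prefix can be ignored.

We first compare the theorem with earlier arguments. Two walks in one environment are independent until they meet, and after meeting either could follow the other. This is the basis of \cite{ZM,Zer,Slo}. To force a meeting in high dimensions, the second walk is started in \cite{OA1} next to a random point $x$ of the first. The posterior probabilities of the values of $x$ are martingales, and the price of this choice is the sum of their maxima. That sum is of the order of the entropy of $x$, which is logarithmic in the scale. We borrow this use of posteriors and of \eqref{eq:transfer}. But we have to restart at every scale, and a logarithmic loss would be fatal.

We remove the loss as follows. After moving $x$ slightly, we arrange that its fine position is revealed only during a short final stretch of the path. Starting points that leave a small cube at the same site are then treated together, so that only an increment of entropy is paid. Contacts at much smaller scales are more costly, but they occur in many separate places, and their cost averages out.

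\begin{proof}[Proof of Theorem \ref{thm:restart}]
We use induction on $a$, and we may assume $Q\ge e^{-\Theta}$.

\step{Step 1: Levels}
Put $\Theta_0=\Theta$, $\Theta_{i+1}=\Theta_i^{10}$, $\ep_i=\Theta_i^{-4}$ and $a_i'=a-\Theta_{i+1}^5$. Let $I$ be the first $i\ge0$ with $a_i'<0$. For $1\le i\le I$ put
\[
\delta_i=e^{-\Theta_i},\qquad\gamma_i=e^{-\Theta_i/2},\qquad a_i=a-\Theta_i^4 .
\]
The \emph{cells} of level $i$ are the $\delta_iK$-tiles. The only cell of level $0$ is $\Z^d$, and $\gamma_0=1$. For $i<I$ let
\[
L_i=\delta_{i+1}K\cap\Box_{a_{i+1}-\Theta_{i+1}},\qquad K_i'=\delta_{i+1}^2K\cap2\Box_{a_i'} .
\]
Since $K$ fits $(a,\Theta)$, the set $K_i'$ contains $X^{a_i'}$ with probability at least $0.99$. It is a body by \eqref{eq:R0}, and it fits $(a_i',\Theta_{i+2})$. Moreover $K_i'\subset2^{-i-6}L_k$ for $k\le i$.

In Step 5 we choose numbers $u_i>0$, with $u_I=1$, and $B_i\in[\Theta_{i+1},\Theta_i^C]$. Put $\theta_i=\ep_i^{-3}/u_i$. A mass discarded at level $i$ is \emph{negligible} if its total over all trials is at most $C\Theta\ep_iQ$. Such losses sum to at most $C\Theta^{-3}Q$.

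\step{Step 2: Making the starting point unpredictable}
For $t\ge\sigma$, let $t^-$ be the first $s\ge\sigma$ for which $X[s,t]$ has $K$-diameter at most $1/2$. The next claim uses only that $\varphi_s(x)\in[0,1]$ is adapted, decreases in $s$ and vanishes after $\tau_b$.

\begin{claim}\label{cl:smooth}
Suppose $P(S_{a_i'}\ge u_i)\ge3/4$ for $i<I$. There is a prefix such that, under \eqref{eq:hyp}, the measures $m$ can be replaced by measures of expected total mass $Q/2$, carried by times with $X_t\in Z+K$, for which
\begin{enumerate}[(a)]
\item each cell of level $i$ has mass at most $\gamma_i$;
\item $\varphi_{t^-}(X_t)\ge1/(2\Theta)$ on the support;
\item $E[\,m\{t\ge j:X_t=x,\ X[j,t]\text{ has $L_i$-diameter}>1\}\mid\F_j]\le2\theta_i$ for all $i<I$, $j\ge\sigma$ and $x$.
\end{enumerate}
\end{claim}

The prefix consists of moves $0,\dots,I-1$. Move $i$ begins with the prefix that the induction hypothesis gives for $(a_i',b+1,\Theta_{i+2},K_i')$. It continues with a fresh walk, run until it leaves its cube of side $R_{a_i'}$ in an independent grid. This walk is conditioned to stay within $K_i'$ of its start, to have $S_{a_i'}\ge u_i$, and to start at distance at least $R_{a_i'-1}/d$ from the boundary of the cube. The conditioning event has probability at least $1/2$. By translation invariance, the displacement of move $i$ takes each value with probability at most $2/u_i$. The pieces of the prefix correspond to increasing sequences of indices, and a piece with last index $k$ has scale at most $a-\Theta_k$. This gives the last assertion of the theorem.

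Suppose we are given, in each trial, adapted increasing sets $D_s^i$ whose final cardinalities have expectations summing over the trials to at most $Q/\theta_i$. We construct measures satisfying (a), (b), and
\begin{equation}\label{eq:avoid}
X_t\notin D_j^i\quad\text{whenever $t$ is in the support and $X[j,t]$ has $L_i$-diameter}>1.
\end{equation}
This suffices. Construct $n\ge\max_i1/\theta_i$ such families in turn and average them. At each turn let $D^i_s$ be the set of $x$ at which the quantity in (c), computed for $1/n$ times the sum of the earlier families, has reached $\theta_i$ by time $s$. That quantity is a supermartingale, so these sets have the required size. The average then satisfies (c).

For $x\in\Z^d$, run moves $i,\dots,I-1$ from $x$ and call the endpoint $x'$. Let $\psi_i(t,x)$ be the expectation, given $\F_t$, of
\[
\varphi_s(x')\,\one\{\text{the moves avoid }X_{<\sigma}\}\prod_{k<i}\one\{x'\notin D^k_{s_k}\}.
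\]
Here $s$ and $s_k$ are the first times after $\sigma$ from which the path up to $t$ has $K$-diameter at most $(1-2^{-i})/2$, respectively $L_k$-diameter at most $1-2^{-i}$. Define $\psi_i^+$ in the same way, but without move $i$ and with the product over $k\le i$. Both functions decrease in $t$. If $X[t,t']$ has $K_i'$-diameter at most $8$, then $\psi_{i+1}(t',\cdot)\ge\psi_i^+(t,\cdot)$.

Put $\alpha_i=1/\Theta-2\sum_{k<i}\ep_k$ and $\Gamma_i=\exp(\Theta_i^6)$. Starting from $m_0=m$, we build measures $m_i$ such that $m_i/\Gamma_i$ is $K$-diffuse and $\psi_i(t,X_t)\ge\alpha_i$ on the support. The mass of $m_i$ carries \emph{labels}, which are sequences of cells of levels $1,\dots,i$. The mass whose label begins with a given sequence of length $k\ge1$ is capped at $2^{-\Theta_k}$, and the total is capped at $1$. Each label has a deterministic territory containing its mass. The territory of the empty label is $Z$.

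Given $m_i$, extend each label by the cell of level $i+1$ in which the mass lies. The new caps hold because $\Gamma_i\delta_{i+1}\le2^{-\Theta_{i+1}}$. The new territory is the $5K_i'$-neighborhood of the intersection of the old one with that cell. Discard the times at which $|D^i_t|>u_i\ep_i/2$; this costs at most $\ep_iQ$. At any remaining time $t$, move $i$ from $X_t$ avoids $X_{<\sigma}$ and ends in $\{\psi_i^+(t,\cdot)\ge\alpha_{i+1}\}$ with probability at least $\ep_i$. Draw $\Theta_{i+1}$ independent grids. With probability at least $1-\ep_i$, there is one of them for which the unconditioned move does all this, and meets its conditioning event, with probability at least $\ep_i/4$. Assign $t$ to such a grid, or discard it if there is none.

Now scan the times $t'\ge\sigma$ in order. Suppose $X_{t'}$ is within $r_0$ of the boundary of a cube of side $R_{a_i'}$ in one of the grids, and $\psi_{i+1}(t',X_{t'})\ge\alpha_{i+1}$. Go through the labels whose territory contains $X_{t'}$, and give each of them mass $2^{-\Theta_{i+1}}$ at $t'$ unless it is \emph{full}. A label is full if it, or an initial segment of it, has reached its cap. Let $m_{i+1}$ be the result, averaged over the grids. A set $z+\delta K$ with $\delta K\supset\B$ comes within $r_0$ of these boundaries with probability at most $Cd\,\Theta_{i+1}\delta R_b/R_{a_i'}$. Hence $m_{i+1}/\Gamma_{i+1}$ is $K$-diffuse.

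The $m_i$-mass of the labels that end up full is at most the mass given out. To bound the rest, apply part (i) at scale $a_i'$, with one trial for each original trial, label, grid and $K_i'$-tile. Its measure is the corresponding part of $m_i$ on the event that the label never fills, divided by $\Gamma_i\delta_{i+1}^2$. The class $\T_y$ consists of the paths that stay within $2K_i'$ of the possible support and first leave a cube of the grid at $y$, together with their final segments. The set $\Y_s$ is $\{\psi_i^+(s,\cdot)\ge\alpha_{i+1}\}$ until the label is full. The hypotheses hold with parameter $\Theta_{i+2}$. During any success some mass is given out, and each such occasion accounts for at most $C^{d(i+2)}\Theta_{i+1}$ trials. Write $Q_i$ for the expected total mass of the $m_i$. The remaining mass is then at most
\[
\Gamma_i\delta_{i+1}^2\Big(\Theta_{i+2}^C\,C^{d(i+2)}\,2^{\Theta_{i+1}}Q_{i+1}+e^{-\Theta_{i+2}}\Big)\le\ep_i(Q_{i+1}+Q).
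\]
This holds for large $d$ whatever the exponent in the induction hypothesis, which is used nowhere else. So $Q_i\le(1+\ep_i)Q_{i+1}+\ep_iQ_i+2\ep_iQ$, and $Q_I\ge Q/2$. After scaling down, $m_I$ satisfies (b) and \eqref{eq:avoid}. It satisfies (a) because at most $C^{d(i+1)}$ labels of length $i$ can put mass in a given cell of level $i$. This proves Claim \ref{cl:smooth}.

\step{Step 3: Marks and their sources}
From now on $m$ is as in Claim \ref{cl:smooth}, and we fix a new independent grid. For a walk $\eta$ from $x$, let $t_i$ be its exit time from the cube of side $R_{a_i}$ containing $x$, for $1\le i\le I$, and let $t_{I+1}=0$. \emph{Piece} $i\ge1$ is $\eta[t_{i+1},t_i)$. Piece $0$ runs from $t_1$ until it first forms a member of $\T_y$. There is one such piece for each $y$ for which this happens, so at most $\Theta$. We consider only \emph{regular} walks, for which each piece $i\ge1$, with its endpoint, has $K$-diameter at most $2\delta_i$. A fresh walk is regular with probability at least $1-2e^{-\Theta_1}$.

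Choose $t$ according to $m$, and let $\eta$ be a fresh walk from $x=X_t$. A \emph{mark of level $i$} is such a configuration in which piece $i$ has a smaller contact index $J$ than all earlier pieces, and $J\ge\sigma$. Note that $J\le t$. Let
\[
\mu_j(x)=E[\,m\{t:X_t=x\}\mid\F_j].
\]
By optional stopping and \eqref{eq:transfer}, the joint distribution of $x$, $X[0,J]$, the rows off $X_{<J}$, and $\eta$ up to the end of piece $i$ can be computed from
\begin{equation}\label{eq:marks}
\sum_jE\sum_x\mu_j(x)\,P^x_\omega(\,\cdot\,,\ J=j),
\end{equation}
in which $\eta$ moves in the environment of $X$. The same is true for longer portions of $\eta$ that avoid $X_{<J}$. A path has only one contact index. So for a stopping time $s$,
\begin{equation}\label{eq:future}
\begin{gathered}
\text{the marks of level $i$ from a cell of level $i$ with $J\ge s$ have conditional}\\
\text{mass at most $\gamma_i$ given $\F_s$ (at most $\Theta$ if $i=0$).}
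\end{gathered}
\end{equation}

Let $\G$ be an event for $(X,t,\eta,\omega')$ with the following property. On $\G$, the walk $\eta$ has $S_{a_{i+1}}\ge u_i$ for all $i<I$, and for each $i\le I$ either piece $i$ or $X[0,t]$ has $W_{b+1}\le u_ie^{B_i}$.

\begin{claim}\label{cl:sources}
There is $\kappa_i\le\Theta_i^C$ such that, apart from negligible mass, the marks of level $i$ in $\G$ from a given cell of level $i$ are dominated by the sum of two measures.
\begin{enumerate}[(a)]
\item \emph{Sources}: pieces with contact index $j$, started from sites $v$ with intensities $g_j(v)$. These increase in $j$ and are determined by $X[0,j]$ and the rows near the cell. Their total is at most $\kappa_i\gamma_i$, and its expectation is at most $\kappa_i$ times the expected mass of the cell.
\item \emph{Continuations}: $X$ itself goes from time $j$ to the start of the piece along a segment of $K$-diameter at most $10\delta_{i+1}$, and then performs the piece. The coefficients of these terms sum to at most $\kappa_i\gamma_i$ along any path.
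\end{enumerate}
\end{claim}

Restrict $m$ to the cell, and drop the index $i$ from $u,B,\theta,\ep,L$. Summed over all starting points, the probability that piece $i$ of a fresh walk meets $X$, subject to the weight bound in $\G$, is at most $\Theta ue^B$. A starting point or the start of a piece is relevant to at most $C^de^\Theta$ pairs of a trial and a cell.

First consider the marks with $\mu_J(x)\le4\theta$; when $i=I$ these are all the marks. Those with $\mu_J(x)<e^{-2B}/u$ have total mass at most $C^de^\Theta\Theta e^{-B}$, which is negligible. For the others, give $x$ the intensity $\max_{k\le j}\mu_k(x)\one\{e^{-2B}/u\le\mu_k(x)\le4\theta\}$, and run the walk to the start of the piece. By \eqref{eq:doob} the expected total is at most $CB$ times the expected mass of the cell. Stop before the total exceeds $B\gamma_i/\ep$. By Markov's inequality and \eqref{eq:future}, the loss is negligible. We call these the \emph{flat} sources.

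Now suppose $\mu_J(x)>4\theta$. Cut time into \emph{blocks}, each ending when $X$ has moved by more than $2$ in the $L$-norm. For $j$ in a block, let $\bar\mu_j$ be defined like $\mu_j$, but counting only times $t$ in this block or the next. By Claim \ref{cl:smooth}(c), $\mu_J(x)\le2\bar\mu_J(x)$. Discarding $x$ near the boundary of its cube of side $R_{a_{i+1}}$, we may assume that the $6L$-neighborhood of the start of the block lies in that cube. Let $p_j(x,y)$ be the quenched probability of leaving the cube at $y$, regularly and avoiding $X_{<j}$. Put
\[
\nu_j(y)=\sum_x\mu_j(x)\one\{\mu_j(x)>4\theta\}\,p_j(x,y).
\]

On $\G$ we have $p(x,y)\le f(y)/u$, with $p$ and $f$ computed in $\omega'$. Discard the marks for which the starting points with this property contribute less than $e^{-2B}f(y)/u$ to $\nu_J(y)$. As $f(y)$ is the sum over all starting points, the same count as before shows that the loss is negligible. The remaining marks satisfy
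\begin{equation}\label{eq:level}
p_J(x,y)\le e^{2B}\nu_J(y),\qquad|\bar\mu_J|\ge e^{-2B}/2,
\end{equation}
where $|\cdot|$ is total mass. These conditions involve no rows on $X_{<J}$, so we may pass to \eqref{eq:marks}. Let $\nu_j^\circ(y)$ be the part of $\nu_j(y)$ from starting points obeying the first condition. Discard the pairs $(j,y)$ with $\nu_j^\circ(y)<\ep\nu_j(y)$, which is negligible.

Call $(j,y)$ \emph{touched} if, given $\F_j$ and $\omega$, with probability at least $1/2$ the paths that meet the rest of the block carry at least half of $\nu_j^\circ(y)$. For such a pair let $h(z)$ be the quenched probability of going from $z$ to the exit $y$ with $K$-diameter at most $3\delta_{i+1}$. Among the paths counted in $p_j(x,y)$, those that visit $\{h<p_j(x,y)/4\}$ have probability at most $p_j(x,y)/4$. Hence, with the maximum taken over the rest of the block,
\[
\frac{\nu_j^\circ(y)}8\le\sum_x2\bar\mu_j(x)\,p_j(x,y)\,P_\omega\big(\max h(X_k)\ge p_j(x,y)/4\mid\F_j\big)\le8|\bar\mu_j|\,P_\omega(A_{j,y}\mid\F_j).
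\]
Here $A_{j,y}$ is the event that $X$ begins such a path to $y$ during the rest of the block, and the second inequality is the strong Markov property. So the touched marks are dominated by continuations of $X$ with coefficient $64|\bar\mu_j|$. All times in the block have the same next exit from the cube. The piece that follows has one contact index. Therefore only one $j$ per block contributes (at most $\Theta$ if $i=0$).

For the untouched pairs, cut the block into \emph{phases} according to the dyadic interval $[A,2A)$ containing the running maximum of $|\bar\mu_j|$. By \eqref{eq:level} only $A\ge e^{-2B}/4$ matters. Resample the rows used by $X$ up to the end of the block. The resulting environment $\omega''$ is independent of that part of $X$. Let $p''$ be its exit kernel. For $z>0$ put $F_{y,z}=\{x:p''(x,y)>z\}$, and let
\[
\Delta_j(y)=\int_0^\infty\bar\mu_j(F_{y,z})\one\{\bar\mu_j(F_{y,z})\ge\ep e^{-2B}/8\}\,dz .
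\]
The paths in $\nu_j^\circ(y)$ that avoid the rest of the block carry at most
\[
2\sum_x\bar\mu_j(x)\min\big(p''(x,y),e^{2B}\nu_j(y)\big)\le2\Delta_j(y)+\ep\nu_j(y)/4 .
\]
So an untouched pair has $\Delta_j(y)\ge\nu_j^\circ(y)/8$ with conditional probability at least $1/2$.

Condition on the path up to the start of a phase, and take maxima over that phase. For dyadic $\lambda$, let $N_\lambda$ be $\lambda$ times the measure of $\{(y,z):\max_j\bar\mu_j(F_{y,z})\ge\lambda\}$. Given $\omega''$, each $\bar\mu_j(F_{y,z})$ is a martingale, and $\sum_y\int\bar\mu_j(F_{y,z})\,dz\le2A$ during the phase. Thus the part of $N_\lambda$ accumulated from any stopping time on has conditional mean at most $2A$. Expanding the square, as in Garsia's lemma \cite{Gar}, gives $EN_\lambda^2\le8A^2$. Summing over $CB$ values of $\lambda$, we find that $N=\sum_y\max_j\Delta_j(y)$ has $EN^2\le CB^2A^2$.

Let $g_j(y)$ be the running maximum of $\nu^\circ_j(y)$ over untouched pairs in the phase, and let $\tilde N$ be the final value of $\sum_yg_j(y)$. When $g_j(y)$ first exceeds a level $z$, the event $\max_j\Delta_j(y)\ge z/8$ has conditional probability at least $1/2$. Expanding the square according to the order of these times gives $E\tilde N^2\le32E[\tilde NN]$. Hence $E\tilde N^2\le CB^2A^2$. Stop these sources before their total exceeds $B^3A/\ep$. This loses at most $C\Theta\ep A/B$. The sum of $A$ over all phases of all blocks has expectation at most $CB$ times the expected mass of the cell, so the loss is negligible. Finally, stop before that sum exceeds $B\gamma_i/\ep$, using \eqref{eq:future} again. This bounds both the sources and the continuations, and Claim \ref{cl:sources} follows.

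\step{Step 4: Placing the marks on the true path}
To \emph{realize} a family of marks at time $t_i$ is to attach nonnegative coefficients to segments $X[s,s']$, $s\ge\sigma$, known at the stopping times $s'$ given $\omega$. Each coefficient comes with a distribution of marks having $J\ge s$, the same $X[0,s]$ and $\eta(t_i)=X_{s'}$. We require that averaging over $X$ gives back the family. The walk $X$ after $s'$ then plays the role of $\eta$ after $t_i$.

\begin{claim}\label{cl:real}
Apart from negligible mass, the marks of levels at least $1$ in $\G$ whose contact index is unchanged at time $t_1$ can be realized at $t_1$. The segments have $K$-diameter at most $1/2$, and the coefficients of one trial sum to at most $\Theta^C$.
\end{claim}

We show by downward induction on $i\ge1$ that the marks of levels at least $i$, with index unchanged at $t_i$, can be realized at $t_i$ as follows. The segments have $K$-diameter at most $C\delta_i$. The coefficients depend only on $X$ and the rows within $C\delta_iK$ of the starting point. They sum to at most $\Theta_i^C\gamma_i$ in each cell of level $i$.

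Consider first the marks of level $i$. For an exit $y$ of a cube of side $R_{a_i}$, let $h_y(z)$ be the quenched probability of going from $z$ to this exit with $K$-diameter at most $3\delta_i$. Discard the pieces from a source $v$ to $y$ that visit $\{h_y<(\ep_i/\kappa_i)h_y(v)\}$. By the Markov property they have probability at most $(\ep_i/\kappa_i)h_y(v)$, so the loss is negligible. Cut time after $\sigma$ into \emph{units}, each ending when $X$ leaves its cube or has moved by $10\delta_i$ in the $K$-norm. Let $A_{U,y}$ be the event that $X$ begins such a path to $y$ during the unit $U$.

Fix a bit of source intensity at $v$. Its pieces to $y$ with $J\in U$ have total probability at most $h_y(v)$. There are none unless $h_y(X_j)\ge(\ep_i/\kappa_i)h_y(v)$ at some $j\in U$ at which this intensity is present. At the first such $j$, the event $A_{U,y}$ has conditional probability at least $(\ep_i/\kappa_i)h_y(v)$. Now condition on $\omega$ and on the path up to the start of $U$. Summing over sources and adding the continuations, we see that the marks with $J\in U$ and exit $y$ have mass at most $2\kappa_i^2\gamma_i/\ep_i$ times the probability of $A_{U,y}$. When $A_{U,y}$ occurs, attach to the segment from the start of $U$ to the exit the ratio of that mass to that probability. This realizes the marks.

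At most two units share an exit time. The coefficients of later units have quenched conditional mean at most $2\kappa_i\gamma_i$, by Claim \ref{cl:sources}. So the sum $\Sigma$ of the coefficients of a cell satisfies $E\Sigma^2\le\Theta_i^C\gamma_iE\Sigma$. Keeping the coefficients in order of time until their sum reaches $\Theta_i^{C}\gamma_i/\ep_i$, we lose negligible mass.

Next consider the marks of higher levels, already realized at $t_{i+1}$. Here $i=0$ is allowed. Let $\Sigma$ be the sum of their coefficients in a cell of level $i$. For a unit $U$ of any higher level, let $\lambda_U$ be the \emph{annealed} conditional mass, given the path up to the start of $U$, of all the marks of that level from this cell with $J\in U$ and index unchanged at $t_{i+1}$. As in \eqref{eq:future}, the sum of the $\lambda_U$ from any stopping time on has conditional mean at most $\gamma_i$. The whole sum has mean at most the expected mass of the cell. We may therefore stop before it exceeds $\gamma_i/\ep_i$.

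Take two coefficients whose starting points are more than $C\delta_{i+1}$ apart in the $K$-norm. One is known before the unit $U$ of the other begins, and they depend on disjoint sets of rows. Given the path, distinct rows are independent. So the conditional mean of the later coefficient, given the path up to the start of $U$ and the earlier coefficient, is bounded by its share of $\lambda_U$. For nearby starting points we use the bound in cells of level $i+1$. Together these give
\[
E\Sigma^2\le\big(2\gamma_i/\ep_i+C^d\Theta_{i+1}^C\gamma_{i+1}\big)E\Sigma\le(3\gamma_i/\ep_i)\,E\Sigma .
\]
Thus we can truncate $\Sigma$ at $\gamma_i/\ep_i^2$, a bound that no longer involves the higher levels. If $i\ge1$, carry each coefficient along the next piece of $X$, removing the marks for which this piece is irregular or lowers the contact index. This completes the induction and proves Claim \ref{cl:real}.

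\step{Step 5: Choosing the numbers $u_i$}
\begin{claim}\label{cl:narrow}
Let $0\le\bar a<a$ and $\bar a\le\bar b$, and let $\Lambda\ge\max(\beta(\bar a),\bar b-\bar a)$ be an integer. There is $u>0$ such that each of the following has probability at least $1-1/\Lambda$: first, $W_{\bar b}(X^{\bar b})\ge u$; second, the part of $X^{\bar b}$ after it leaves its cube of side $R_{\bar a}$ has $W_{\bar b}\le u\exp(\Lambda^C)$.
\end{claim}

If $\bar a<\Lambda^{100}$, then $\Phi(\bar b)\le\Lambda^{102}$ and $u=1$ works. Otherwise let $u$ be a $1/\Lambda$-quantile of $W_{\bar b}(X^{\bar b})$. Suppose that the later part has weight above $ue^M$ with probability more than $1/\Lambda$, where $M=\Lambda^{C_1}$ and $C_1$ is large.

We run Steps 1--4 with $(\bar a,\bar b,\Lambda^2,\Box_{\bar a-1})$ in place of $(a,b,\Theta,K)$. There is one trial, with $\sigma=0$ and
\[
\varphi_s(x)=\one\{|x|_\infty\ge R_{\bar a}/4,\ \ s<\tau_{\bar a},\ \ W_{\bar b}(X[0,s\wedge\tau_{\bar a-1}])\le u\}.
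\]
On the event $W_{\bar b}(X^{\bar a-1})\le u$, let $m$ be the crossing measure that follows the first arrival at distance $R_{\bar a}/2$. Then $Q\ge1/(4\Lambda)$. Take $u_i=u\exp(-\Theta_{i+2}^5)$ for $i<I$. By Lemma \ref{lem:basin}, Claim \ref{cl:smooth} applies. Let piece $0$ run until it has moved by $3R_{\bar b}$.

Let $\G$ be the event that $W_{\bar b+1}(X^{\bar b+1})\le u\exp(\Lambda^{10})$, that the later part of $\eta$ has weight above $ue^M$, and that $\eta$ is regular with $S_{a_1}\ge ue^{M/2}$ and $S_{a_{i+1}}\ge u_i$ for all $i<I$. We have
\begin{equation}\label{eq:incr}
E\log\frac{W_{\bar b+1}(X^{\bar b+1})}{W_{\bar a-1}(X^{\bar a-1})}\le2\Lambda^2 .
\end{equation}
By this and Lemma \ref{lem:basin}, $\G$ has mass at least $Q/(4\Lambda)$. It satisfies the requirement of Step 3 with $B_i\le\Theta_i^C$, through the weight of $X[0,t]$. The part of $\G$ in which piece $0$ meets $X[0,t]$ has mass at most $\exp(\Lambda^{10}-M/2)$, by the bound on $S_{a_1}$ and a sum over starting points. Claim \ref{cl:real} now shows that, with probability at least $\Lambda^{-C}$, the walk $X$ has $W_{\bar b}(X^{\bar a-1})\le u$ and goes on to perform a segment of weight above $ue^M$ before $\tau_{\bar b+1}$. This $C$ does not depend on $C_1$. For large $C_1$ we contradict \eqref{eq:incr}, which proves Claim \ref{cl:narrow}.

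We return to the original data. For $i<I$ apply the claim with $(\bar a,\bar b,\Lambda)=(a_{i+1},b+1,\Theta_{i+2})$, and put $u_i=ue^{-\Lambda^5}$. By Lemma \ref{lem:basin}, each of $S_{a_{i+1}}\ge u_i$ and $S_{a_i'}\ge u_i$ fails with probability at most $2/\Lambda$. For suitable $B_i\le\Theta_i^C$, piece $i$ has $W_{b+1}\le u_ie^{B_i}$ except with probability $\ep_i$. The latter is true for $i=I$ as well, since $\Phi(b+1)\le\Theta_{I+1}^7$.

\step{Step 6: Finishing the argument}
Let $\G$ be the event that $\eta$ is regular, satisfies these bounds, and has an initial segment counted in $\varphi_{t^-}(X_t)$. Its total mass is at least $Q/(5\Theta)$. That segment lasts at least until $t_1$. Its contact index satisfies $\sigma\le J\le t$, so its class belongs to $\Y_{J^-}$.

If the index is attained before piece $0$, use Claim \ref{cl:real}. Whenever the continuation of $X$ behaves as $\G$ requires, the trial has a success. So these configurations have mass at most $\Theta^C$ times the probability of a success. The same holds for the continuations of level $0$.

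For the sources of level $0$, let $h_y(z)$ be the quenched probability of beginning a member of $\T_y$ at $z$. Then $\sum_yh_y\le\Theta$. Put $\ep'=\ep_0/\kappa_0$, and discard the pieces from $v$ that visit $\{h_y<\ep'h_y(v)\}$. Let $T$ be the first time at which a success is completed. The marks with $J>T$ have mass at most $\kappa_0\Theta P(T<\infty)$. For each bit of intensity at $v$ and each $y$, consider the first $j\le T$ at which it is present, $y\in\Y_{j^-}$, and $h_y(X_j)\ge\ep'h_y(v)$. As in Step 4, its marks with $J\le T$ are bounded by $1/\ep'$ times the probability that $X$ begins a member of $\T_y$ at this $j$. Such a segment is a success and contains the time $T$, so there are at most $\Theta$ values of $y$ for which it occurs. These marks thus have mass at most $(\kappa_0\Theta/\ep')P(T<\infty)$. This proves (i).

For (ii), all contributions except those of the flat sources of level $0$ can be charged to successes that start within $CK_*$ of $Z$. A window meets at most $\Theta^C$ tiles, so it remains to treat those flat sources. Add them over all trials. Their intensities on starting points depend only on $X$, and total at most $\Theta^C$ per tile.

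Fix a window, with initial time $\vartheta$, and a tile. For $j$ in the window, let $G_j(v)$ be the total intensity of the source walks whose piece $0$ first enters the tile at $v$, having avoided $X_{<\vartheta}$ and having size at most $2\Theta$. Consider a mark with $J$ in the window and $X_J$ in the tile, and condition on $X[0,J]$ and $\eta$. The walks counted in $G_J$ use only unexamined rows until they enter one of the at most $\Theta^C$ tiles met by $X[\vartheta,J]$ or $\eta$. By translation invariance, fresh walks of size at most $2\Theta$ enter a given tile with total expected intensity at most $\Theta^C$. So the conditional mean of $|G_J|$ is at most $\Theta^C$. Apart from negligible mass, $|G_J|\le\Theta^C/\ep_0$.

We can now repeat the argument for (i) with the increasing sources $G_j$, stopped at this bound, and with the successes that start in this window and tile. Each source walk enters at most $\Theta^C$ tiles, so the discarded pieces remain negligible if we divide $\ep'$ by $\Theta^C$. Summing over windows and tiles gives (ii).
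\end{proof}

\section{Transience in High Dimensions}\label{sec:trans}

\begin{thm}\label{thm:main}
There are universal constants $d_0$ and $C$ such that the following hold whenever $d\ge d_0$ and (C1), (C2) and (C3) are satisfied.
\begin{enumerate}[(i)]
\item For all large $R$, the expected number of sites visited before leaving $[-R,R]^d$ is at most $R^{C\log d}$.
\item The probability that the walk returns to the origin after visiting $n\ge2$ distinct sites is at most $C'n^{-1/d}\log n$. In particular, almost surely the walk visits every site finitely often.
\end{enumerate}
\end{thm}

Theorem \ref{thm:restart} lets us join pieces of fresh walks, at a cost polynomial in $d$ for each junction. Its second part shows that the walk cannot visit many tiles without performing any given thin path of reasonable probability. Together these make the range thin over a first interval of scales. A thin range can be avoided by joining $d$ pieces that point in independent directions, and this carries the bound to all larger scales. Finally, frequent returns would force the range to be nearly invariant under its own translations.

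\subsection{Steering}

A \emph{cost} is a translation invariant function of finite paths that is subadditive under concatenation and does not increase on passing to a segment. Given a body $K$, let $c_0$ bound the cost of paths of $K$-diameter at most $4$.

\begin{lem}\label{lem:join}
Let $a,b,\Theta,K$ be as in Theorem \ref{thm:restart}, and suppose that paths of cost at most $c_0+c_1+c_2$ have diameter less than $R_b$. Assume that with probability $q\ge e^{-\Theta/2}$ the walk reaches, at cost at most $c_1$, a point $y$ with $y+3K\subset A$. Assume that from each site of $A$ a fresh walk reaches $F$ at cost at most $c_2$ with probability at least $1/\Theta$. Then the walk reaches $F+4K$ at cost at most $c_1+c_2+2c_0$ with probability at least $q\Theta^{-C}$.
\end{lem}

\begin{proof}
We may assume that $y\notin F+4K$ on half of the given event. On that half, let $m$ be the crossing measure that follows the visit to $y$. Use one trial with $\sigma=0$, which is on while $X[0,s]$ has cost at most $c_1+c_0$. Its one class consists of the paths of cost at most $c_2$ ending in $F$. Apply Theorem \ref{thm:restart}(i).
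\end{proof}

We will iterate this lemma $j$ times, with $(j\Theta)^2$ in place of $\Theta$, provided that paths of the total cost have diameter less than $R_b$. In particular, suppose $K\subset\{|\ell\cdot x|\le t/20\}$, and the walk reaches $\{\ell\cdot x\ge t\}$ at cost at most $c_2$ with probability at least $1/\Theta$. Then
\begin{equation}\label{eq:steer}
P\big(X\text{ reaches }\{\ell\cdot x\ge jt/2\}\text{ at cost at most }j(c_2+2c_0)\big)\ge(j\Theta)^{-Cj}.
\end{equation}

The next lemma says that no direction can lag far behind the fastest one.

\begin{lem}\label{lem:grow}
There is a universal $C_1$ such that the following hold for every $a\ge0$.
\begin{enumerate}[(a)]
\item If $P(\ext_\ell(X^a)\ge t)\ge\ep$ and $k\ge C_1\log(\beta(a)/\ep)$, then $P(\ext_\ell(X^{a+k})\ge2t)\ge1/2$.
\item An intersection of at most $3d$ slabs, each containing a set $\{|\ell\cdot x|\le t/d^3\}$ with $P(\ext_\ell(X^a)\ge t)<1/2$, fits $(a,\beta(a)^3)$.
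\end{enumerate}
\end{lem}

\begin{proof}
Assume (a) below $a$. Suppose $\ext_\ell(X^{a-D})>\delta t/d^3$ with probability at least $\delta/(3d)$. Apply (a) about $\log_2(d^3/\delta)$ times. Each application takes at most $2C_1\log(3d\beta(a)(1+D)/\delta)$ scales, and the total is at most $D$ if $D\ge\beta(a)^3\log^3(1/\delta)$. This gives $P(\ext_\ell(X^a)\ge t)\ge1/2$. So (b) holds at $a$.

For (a) we may assume that $P(\ext_\ell(X^a)\ge2t)<1/2$ and that $k$ is minimal. Then $K=\Box_a\cap\{|\ell\cdot x|\le t/20\}$ is a body by \eqref{eq:R0}, and (b) applies to it. Use \eqref{eq:steer} with $j=10$ and the diameter as cost. With probability at least $(\ep/\beta(a))^C$, a fresh walk changes $\ell\cdot x$ by $5t$ along a path of diameter at most $R_{a+2}$.

For $1\le n\le100^{k-2}/20$, let $\sigma_n$ be the first time at distance $10nR_{a+2}$. Trial $n$ is on from $\sigma_n$ until $\sigma_{n+1}$ or until $X$ leaves $\{|\ell\cdot x|<2t\}$. Its measure is the crossing measure following the arrival at distance $(10n+5)R_{a+2}$, if the crossing is completed while the trial is on. Its class consists of the paths of diameter at most $R_{a+2}$ that end outside the slab. These paths are too short to reach $X_{<\sigma_n}$ from near the support, so \eqref{eq:hyp} holds with $\Theta=(\beta(a)/\ep)^C$. Every success straddles the exit time from the slab, so at most two trials succeed. Hence
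\[
c\,100^k\,P(\ext_\ell(X^{a+k})<2t)\le(\beta(a)/\ep)^C,
\]
which proves (a) for large $C_1$.
\end{proof}

\subsection{A first interval of scales}

Fix a large $r$ with $\beta(r)\le Cd$. \emph{From now on $K=K_r$, and sizes $|\pi|$ of paths are $K$-sizes.} By Lemma \ref{lem:grow}(b), $K$ fits $(r,d^4)$. The maximal inequality gives, for $t\ge C$ and $w\ge1$,
\begin{equation}\label{eq:weak}
\#\{a\in[r,r+w]:\beta(a)>td\}\le Cw/t .
\end{equation}
Say that $X^s$ \emph{covers} a symmetric convex set $A$ if $P(\ext_\ell(X^s)\ge h_A(\ell))\ge1/2$ for all $\ell$. Start from \eqref{eq:Ka} and apply Lemma \ref{lem:grow}(a) at scales with $\beta\le Cd$. By \eqref{eq:weak}, for $w\ge C\log d$ and $r\le s\le r+w$,
\begin{equation}\label{eq:cover}
X^{s+w}\text{ covers }2^{cw/\log d}K_s/(4d).
\end{equation}

\begin{lem}\label{lem:size}
Let $N\ge e^d$ be an integer. Suppose $P(\ext_\ell(X^r)\ge2t)<1/2$, and that with probability at least $1/(20d)$ the walk leaves $\{|\ell\cdot x|<t\}$ with size at most $N$. Then the walk stopped on leaving $\{|\ell\cdot x|<d^{1/3}t\}$, or at $\tau_{r+N}$, has expected size at most $N^C$.
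\end{lem}

\begin{proof}
Use the body $K'=K\cap\{|\ell\cdot x|\le t/20\}$ at scale $r$. A path of size $n$ has diameter at most $CdnR_r$. So \eqref{eq:steer} applies with the size as cost, $j=\lceil\sqrt d\,\rceil$ and $\Theta=(d\log N)^C$. With probability at least $1/N$, a fresh walk changes $\ell\cdot x$ by $3d^{1/3}t$ with size at most $N'=N^C$.

Apply Theorem \ref{thm:restart}(ii) with $K_*=K$ and windows of size $3N'$. The trials are on until the walk is stopped. The class consists of the paths of size at most $N'$ ending outside the larger slab. For each tile, take the $K'$-crossing measure that follows its first visit, if the crossing is completed in time. This omits at most $C^d$ visited tiles. Every success straddles the exit time, so at most three windows are counted.
\end{proof}

Taking $\ell$ to be a coordinate direction and $t=R_s$, we find that for $s\ge r$ and $N\ge e^d$,
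\begin{equation}\label{eq:ten}
P(|X^s|\le N)\ge1/4\quad\Longrightarrow\quad E|X^{s+10}|\le N^C .
\end{equation}

\begin{lem}\label{lem:seed}
For each $k$ there is $C_k$ such that, for large $d$, there are scales $r<s<s'\le r+C_kd$ with $E|X^{s'}|\le e^{C_kd}$ and the following property. The walk $X^s$ covers a set of volume at least $d^{(k-C)d}\vol K$, and $X^{s'}$ covers a set of volume at least $d^{(k-C)d}\vol K_s$.
\end{lem}

\begin{proof}
Suppose $t(\ell)$ is homogeneous, bounded on the unit sphere, and satisfies the hypotheses of Lemma \ref{lem:size} for all $\ell$, with one $N$. Apply that lemma $3k$ times. For each $\ell$, with probability at least $3/4$, the walk reaches extent $d^kt(\ell)$ with size at most $N^{C_k}$. Let $s>r$ be the first scale at which $P(\ext_\ell(X^s)\ge d^kt(\ell))\ge1/2$ for all $\ell$; it exists by \eqref{eq:cover}. Some $\ell$ fails this condition at $s-1$. Hence $P(|X^{s-1}|\le N^{C_k})\ge1/4$. This gives $s-r\le C_k\log N$, and \eqref{eq:ten} bounds $E|X^s|$.

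Use this first with $N=\lceil e^d\rceil$ and with $t(\ell)$ the largest median of $\ext_\ell(X^r)$. The hypotheses hold since $P(X^r\subset K)\ge9/10$. By Lemma \ref{lem:grow}(a), $X^r$ covers $K_{r'}/(4d)$ for $r'=r-\lceil C\log d\rceil$. Also $\vol K_{r'}\ge d^{-Cd}\vol K$, because $\beta(r)\le Cd$. This gives $s$. Use it again with $N=\lceil 20d\,E|X^s|+e^d\rceil$ and with $t(\ell)$ the largest $t$ for which $P(\ext_\ell(X^s)\ge t)\ge1/(10d)$. By \eqref{eq:Ka}, this gives $s'$.
\end{proof}

\subsection{Escaping from small sets}

The following form of Pl\"unnecke's inequality is proved in Appendix \ref{app}.

\begin{lem}\label{lem:vol}
Suppose $X^s$ covers $A$, and let $\mathcal A$ be an event for $X^s$ of probability at least $3/4$. There are random paths $\pi_1,\dots,\pi_d$ such that, given the earlier ones, $\pi_i$ has the law of $X^s$ conditioned on a subevent of $\mathcal A$ of probability at least $1/4$, and such that $\Pi=\bigcup_i\pi_i+([-r_0,r_0]^d\cap\Z^d)$ satisfies
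\[
(\#(F+\Pi))^d\ge(2d)^{-d}\vol(A)\,(\#F)^{d-1}\quad\text{for every finite }F\subset\Z^d.
\]
\end{lem}

\begin{lem}\label{lem:escape}
Suppose $X^s$ covers $A$ and has cost at most $c_2$ with probability at least $3/4$. Let $\Theta\ge d^4$ be such that paths of cost at most $3d(c_0+c_2)$ have diameter less than $R_{r+\Theta}$. Let $H\supset K$ be a body, and let $T\subset\Z^d$ satisfy $(8d)^d(\#T)^2<\vol A\,\vol H$. Then from any start a fresh walk comes within $H$-distance $9d$ of $\Z^d\setminus T$, at cost at most $3d(c_0+c_2)$, with probability at least $\Theta^{-Cd}$.
\end{lem}

\begin{proof}
Put $T_0=T$. Let $T_{i+1}\subset T_i$ be the set of $x$ for which the following has probability less than $1/(8d)$: the path $x+X^s$ has cost at most $c_2$ and comes within distance $r_0$ of $\Z^d\setminus T_i$. With $\Pi$ as in Lemma \ref{lem:vol}, each $x\in T_{i+1}$ has $x+\Pi\subset T_i$ with probability at least $1/2$. So for some value of $\Pi$ this holds on half of $T_{i+1}$, and
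\[
\#T_{i+1}\le4d\,\#T_i\,(\#T/\vol A)^{1/d}.
\]
Therefore $\#T_d<2^{-d}\vol H\le\#(H\cap\Z^d)$, and every site is within $H$-distance $1$ of the complement of $T_d$. From a site within $H$-distance $\rho$ of the complement of $T_{i+1}$, a fresh walk comes within $\rho+1$ of the complement of $T_i$, at cost at most $c_2$, with probability at least $1/(8d)$. Apply Lemma \ref{lem:join} $d$ times. Each application adds at most $8$ to the distance.
\end{proof}

\subsection{All larger scales}

Put $\mathfrak h(w)=\log E|X^{r+w}|$.

\begin{prop}\label{prop:step}
There is a universal $C_*$ with the following property. Let $w\ge1$ and $r<s<s'\le r+(d+w)^2$, and put $G=C_*\big(\mathfrak h(s'-r)+(d+w)\log d\big)$. Suppose $X^s$ covers a set of volume $e^G\vol K$, and $X^{s'}$ covers a set of volume $e^G\vol K_s$. Then $\mathfrak h(w)\le G$.
\end{prop}

The idea is to measure time by the volume that the walk has covered. In each short interval of this clock the walk finds a place from which a fresh walk would avoid its past. A few restarts of increasing length turn this into a fair chance of leaving the next box. So the volume grows only by a factor polynomial in $d$ from one typical scale to the next.

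\begin{proof}
\step{Step 1: The clock}
Let $C_2$ be a large constant and $H=(d+w)^{4C_2}K_s$. Put
\[
v(\pi)=\frac1{d!\,\vol H}\int_{\R^d}e^{-\operatorname{dist}_H(x,\pi)}\,dx .
\]
This is increasing and subadditive in the set $\pi$, and equals $1$ for a point. Passing to the $\rho H$-neighborhood multiplies it by at most $e^\rho$. Hence $v(\pi)\le e|\pi|_H$. Conversely, a subset of $\pi$ that is $1$-separated in the $H$-norm has at most $d^{Cd}v(\pi)$ points.

For $r\le b<r+w$ define integers $k_1,\dots,k_q$ as follows. If $\lceil\beta(b)\rceil^2+\log^4(d+w)\le b-r$, put $k_1=\lceil\beta(b)\rceil^2$ and $k_{i+1}=k_i^2$, up to the first term $k_{q-1}\ge\log^2(d+w)$. Otherwise put $q=1$. In both cases $k_q=d+w$. Let $b_i=b-k_i\ge r$ for $i<q$, and $b_q=r$. Define
\[
M_r=(d+w)^{C_2d},\qquad M_{b+1}=2k_1^{C_2}M_b .
\]
By \eqref{eq:weak}, the sum of $\log\beta(b)$ is at most $Cw\log d$, and $q=1$ for at most $C(d^2+d\sqrt w)$ values of $b$. Considering $w\le d^4$ and $w>d^4$ separately, we get $\log M_{r+w}\le CC_2(d+w)\log d$. We prove by induction on $b\le r+w$ that
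\begin{equation}\label{eq:clock}
P(v(X^b)\le M_b)\ge1/2 .
\end{equation}
This holds for $b=r$ by \eqref{eq:Ka}.

\step{Step 2: From the clock to the size}
We claim that \eqref{eq:clock} implies
\begin{equation}\label{eq:N1}
\log E|X^{b+10}|\le C\big(\mathfrak h(s'-r)+C_2(d+w)\log d\big).
\end{equation}
For $b=r+w$ this is the proposition.

Stop $X$ at $\tau_b$ or when $v$ exceeds $M_b$. Before then, the $30dH$-neighborhood $T$ of the path has at most $d^{Cd}M_b\vol H$ sites. For large $C_*$, Lemma \ref{lem:escape} applies to $T$ at scale $s'$, with the size as cost. So there is $N$ with $\log N\le C(\mathfrak h(s'-r)+d\log(d+w))$ such that, with probability at least $1/N$, a fresh walk reaches $H$-distance $20d$ from the path with size at most $N$.

Apply Theorem \ref{thm:restart}(ii) with the measures used in Lemma \ref{lem:size} and windows of size $3N$. For each tile $y$, let $\T_y$ consist of the paths of size at most $N$ ending in $y$. Until the walk is stopped, let $\Y_t$ be the set of tiles at $H$-distance more than $10$ from $X[0,t]$. Successes that start at least three windows apart end at points that are $10$-separated in the $H$-norm. So at most $d^{Cd}M_b$ windows are counted. The stopped walk therefore has expected size at most $N^CM_b$. Now \eqref{eq:clock} and \eqref{eq:ten} give \eqref{eq:N1}.

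\step{Step 3: Intervals and bad sets}
Assume \eqref{eq:clock} up to $b$, and put $N_1=E|X^{b+10}|$. Let $n_0=1$, $n_i=k_i^{C_2}n_{i-1}$ and $\Psi_i=M_{b+1}/n_i$. Then $\Psi_1=2M_b$ and $n_q\le(d+w)^{3C_2}$. Since $M_{b-k}\le d^{-k}M_b$, we also have $M_{b_i}\le\Psi_{i+1}$ for $1\le i<q$.

The \emph{intervals of level $i$} lie between the times at which $v(X[0,t])$ passes successive multiples of $\Psi_i$, up to $M_{b+1}$. An interval is \emph{complete} if it ends before $\tau_{b+1}$ and before the size of $X$ exceeds $100N_1$. The \emph{past} of an interval is the set of sites visited before it begins. It suffices to show that the single interval of level $0$ is complete with probability at most $1/4$.

Let $K^{(i)}=\Box_{b_i}/(10d)$ for $1\le i<q$, and $K^{(q)}=K$. At level $i$ we will use Theorem \ref{thm:restart} with lower scale $b_i$, upper scale $b+10+\lceil\log d\rceil$, body $K^\circ_i=K^{(i)}/(1000d)$, and $\Theta=k_i^C$. Let $\Xi_i$ be the prefix for these data.

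We need a path that leaves the next box. Let the cost of $\pi$ be $1+\operatorname{diam}(\pi)/R_b$ plus the largest number of disjoint segments of $\pi$ that have $v>M_b$ and lie in no translate of $4K_1^\circ$. Apply \eqref{eq:steer} with $j=600$ to a coordinate direction, using \eqref{eq:clock}. With probability at least $p=k_1^{-C}$, a fresh walk moves by $3R_{b+1}$ at cost at most $C$, before $\tau_{b+10}$.

Let \emph{test path} $1$ be $\Xi_1$ followed by a fresh copy of $X^{b+10}$. For $1\le i<q$, let test path $i+1$ be $\Xi_{i+1}$ followed by a fresh walk, run until it leaves its cube of side $R_{b_i}$ in an independent grid. Put $\zeta=(d+w)^{-C}$, much smaller than $p$ and $10^{-q}$. Except with probability $\zeta$, each test path has size at most $N_2=(d+w)^CN_1$. Indeed, the prefix has at most $2(d+w)^5$ pieces of scale above $r-(d+w)^5$, each of expected size at most $2N_1$. For larger $D$ it has at most $2D$ pieces of scale $r-D$. Since $K$ fits $(r,d^4)$, each of these lies in a translate of $\zeta D^{-3}K$, except with probability $2\zeta D^{-3}$.

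For a finite set $O$ let $\mathcal S_0(O)=\emptyset$. Let $\mathcal S_i(O)$ be the set of $x$ such that, with probability at least $\zeta$, test path $i$ from $x$ has size at most $N_2$ and either meets $O$ or ends in $\mathcal S_{i-1}(O)$. These sets increase with $O$ and commute with translations, so $\mathcal S_q(O)+30dK\subset\mathcal S_q(O+30dK)$ on the lattice. If $O$ has size at most $100N_1$, summing over $x$ gives
\begin{equation}\label{eq:bad}
\#\big(\mathcal S_q(O)+30dK\big)\le(2/\zeta)^q\,d^{Cd}N_1N_2\vol K .
\end{equation}

Let $O$ be the past of an interval. An interval of level $q$ is \emph{good} if, before its last ten units of $v$, it reaches $K$-distance more than $5$ from $\mathcal S_q(O)$. For $1\le i<q$, an interval is \emph{hit} for a grid if it visits a site outside $\mathcal S_i(O)$ within $r_0$ of the boundary of a cube of side $R_{b_i}$. It is good if it is hit with probability at least $1/2$ over the grid. The interval of level $0$ is never good.

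A good interval of level $i$ carries a $K^{(i)}$-diffuse measure of mass at least $1/4$ on sites outside $\mathcal S_i(O)$. For $i=q$ take the next crossing measure. For $i<q$ take the distribution of the first hit. In particular, a good interval lies in no translate of $4K_i^\circ$. Let $f_in_i$ be the expected number of complete intervals of level $i$ that are not good. We must show $f_0\le1/4$.

\step{Step 4: The shortest intervals}
Put $\rho=1/(8n_q)$. The $\rho H$-neighborhood of the past accounts for at most $\Psi_q/4$ of the increase of $v$ during an interval of level $q$. So a complete interval, before its last twenty units, visits at least $\Psi_q/10$ different $H$-tiles at $H$-distance more than $\rho$ from its past.

By \eqref{eq:N1} and \eqref{eq:bad}, for large $C_*$ we can apply Lemma \ref{lem:escape} to $\mathcal S_q(O)+30dK$. We do so at scale $s$, with $K$ in place of $H$ and with the $K_s$-diameter as cost. With probability at least $(d+w)^{-Cd}$, a fresh walk reaches $K$-distance more than $10$ from $\mathcal S_q(O)$ along a path of $K_s$-diameter at most $Cd^2$. By the choice of $H$, such a path from near one of the sites above avoids $O$.

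Use one trial for each interval and $H$-tile, with body $K$ at scale $r$. It is on from the start of the interval until its end, or until the walk is at $K$-distance more than $5$ from $\mathcal S_q(O)$. Its class consists of the paths just described that stay within $H$ of the tile. If the interval is complete and not good, its measure is the crossing measure following the first of the above visits to the tile. All successes in an interval straddle the same time, so at most $C^d$ of its trials succeed. Theorem \ref{thm:restart}(i) gives $f_q\Psi_q\le(d+w)^{Cd}$, with $C$ independent of $C_2$. Since $\Psi_q\ge(d+w)^{C_2(d-3)}$, we obtain $f_q\le1/(d+w)$.

\step{Step 5: Passing to longer intervals}
Let $1\le i<q$. Call an interval of level $i+1$ a \emph{child} of the interval of level $i$ that contains it. Fix a grid, and use one trial for each child. The trial is on only if the previous child of the same parent was good. It is then on from the start of the child until its end, or until the parent is hit. Its class consists of the paths with $v\le\Psi_{i+1}$ and diameter at most $3R_{b_i}$ that end at a site which would make the parent hit. If the child is good and the parent is complete and not hit, take the measure of the child, restricted to the times at which \eqref{eq:hyp} holds.

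The support lies outside $\mathcal S_{i+1}$ of the past of the child, and $v(X^{b_i})\le\Psi_{i+1}$ with probability at least $1/2$. So, at a given time of a trial that is on, \eqref{eq:hyp} fails for a set of grids of probability at most $10^{-i-3}$. Hence the average of $Q$ over the grid is at least
\[
\tfrac18\big((f_i-2f_{i+1})n_{i+1}-n_i\big)-10^{-i-3}n_{i+1}.
\]

All successes in one parent straddle the time at which it is hit or ends. The segment $X[j,j']$ of a success meets at most three children. The short segment before it contains no good child. Since every trial that is on follows a good child, at most $C$ trials per parent succeed. Thus $Q\le k_{i+1}^Cn_i$, and for large $C_2$,
\begin{equation}\label{eq:frec}
f_i\le2f_{i+1}+10^{-i-2}+1/k_{i+1}.
\end{equation}

The same inequality holds for $i=0$. Here no grid is needed. The class consists of the paths of cost at most $C$ that end at distance at least $R_{b+1}$ from the origin, and the trials are switched off at $\tau_{b+1}$. By the definitions of $p$ and $\mathcal S_1$, the left side of \eqref{eq:hyp} is at least $p/2$. A path of cost at most $C$ contains at most $C$ good intervals of level $1$, so again at most $C$ trials succeed.

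Since $2^q\le C\log(d+w)$, iterating \eqref{eq:frec} gives $f_0\le1/4$. This proves \eqref{eq:clock} for $b+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We show that
\begin{equation}\label{eq:h}
\mathfrak h(w)\le2C_*(d+w)\log d\quad\text{for all }w\ge1 .
\end{equation}
For $w\le10C_*d$, take $s$ and $s'$ from Lemma \ref{lem:seed}, with $k$ a large universal constant. Then $\mathfrak h(s'-r)\le C_kd\le d\log d$, and Proposition \ref{prop:step} gives \eqref{eq:h}.

For larger $w$ use induction, with $s=r+\lceil w/\sqrt d\,\rceil$ and $s'=2s-r$. The induction hypothesis gives $\mathfrak h(s'-r)\le(d+w)\log d$. By \eqref{eq:cover}, the two volume ratios are at least $\exp(c\sqrt d\,w/\log d)$, which exceeds $e^G$. So Proposition \ref{prop:step} applies again. A translate of $K$ contains at most $C'$ sites, and (i) follows from \eqref{eq:h}.
\end{proof}

\subsection{Returns to the origin}

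Let $p_n$ be the probability that the walk is at its starting point at some time when it has visited at least $n$ and fewer than $2n$ sites. On that event let $\mathcal L$ be its range at the first such time. Let $\mathcal R_n$ be the set of the first $n$ sites visited by an independent walk.

\begin{lem}\label{lem:loop}
For $n\ge2$ we have $p_n\,E[\#(\mathcal R_n-\mathcal L)\mid\mathcal L\text{ exists}]\le C'n\log n$.
\end{lem}

\begin{proof}
The left side is the sum over $x$ of the probability that a fresh walk from $x$ makes such a loop and that the loop meets $\mathcal R_n$. Run the loop first, and then $X$ until it meets the loop. By \eqref{eq:transfer}, this probability is unchanged if both walks use one environment.

Let $g(z,x)$ be the quenched probability of going from $z$ to $x$ through at most $2n$ distinct sites. After first meeting $\mathcal R_n$, the loop must do this. So the probability is at most $E\max_{z\in\mathcal R_n}g(z,x)$. Put $q_x=P(x\in\mathcal R_{3n})$. By the quenched Markov property, the maximum exceeds $t$ with probability at most $q_x/t$. Its mean is therefore at most $q_x(1+\log(1/q_x))$. Finally, $\sum_xq_x=3n$, and $q_x$ vanishes outside a set of $C'n^d$ sites.
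\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $n$ be large and $p_n>0$. By \eqref{eq:h} there is $w\ge c\log n/\log d$ such that $X^{r+w}$ visits fewer than $n$ sites with probability at least $3/4$. By \eqref{eq:cover}, it covers a set of volume at least $n^{cd/\log^2d}\ge n^2$.

By Lemma \ref{lem:loop} there is a deterministic set $F$ with $\#F\ge n$ and $E\#(F+\mathcal R_n)\le C'n\log n/p_n$. Take $\Pi$ from Lemma \ref{lem:vol}, with $\mathcal A$ the event that fewer than $n$ sites are visited. Then $E\#(F+\Pi)\le C'n\log n/p_n$ as well, and
\[
(C'n\log n/p_n)^d\ge(2d)^{-d}\,n^2\,n^{d-1}.
\]
Thus $p_n\le C'n^{-1/d}\log n$. Summing over $n,2n,4n,\dots$ gives the stated bound.

The range is almost surely infinite, so the walk returns to the origin finitely often. By translation invariance, almost surely every site is a transient state of the quenched chain.
\end{proof}

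\subsection{Further remarks}

Large dimension is used to compare two exponents. A restart costs a power of $d$, so the range has dimension at most $C\log d$. The volume available to the walk has exponent at least $cd/\log d$. These estimates give nothing in dimension three.

Lemmas \ref{lem:vol} and \ref{lem:loop}, however, hold in every dimension. The last proof therefore shows that the rest of Kalikow's question would follow from a lower bound on displacement that is much weaker than diffusivity.

\begin{conj}
Let $d\ge3$ and assume (C1), (C2) and (C3). There is $\ep>0$ such that, for all large $n$ and every unit vector $\ell$, with probability at least $1/2$ the walk leaves $\{|\ell\cdot x|<n^{1/d+\ep}\}$ before it has visited $n$ sites.
\end{conj}

\appendix

\section{Two Auxiliary Lemmas}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:basin}]
Let $b'=b+\Lambda$, and fix a cube of side $R_{b'}$. All walks are stopped on leaving it, and only meetings inside it count. For a path $\eta$, let $w(\eta)$ be the sum over starting points in the cube of the probability that a fresh walk meets $\eta$. We first show that, for $\eta$ started uniformly in the cube and for $u>0$ and $k\ge4$,
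\begin{equation}\label{eq:dyadic}
P\big(2^ku\le w(\eta)<2^{k+1}u,\ S_{b'}\le u\big)\le C\,2^{-k/4}.
\end{equation}

Put $v=2^ku$ and $\ep=2^{-k/4}$, and let $\mathcal C$ be the class of paths with $w<2v$. Let $\eta$ go from $z$ to the exit $y$ in the environment $\omega'$. Write $p(z,y)$ for the exit probability and $p^{\mathcal C}(z,y)$ for its restriction to $\mathcal C$. The event $p^{\mathcal C}(z,y)<\ep p(z,y)$, $\eta\in\mathcal C$, has probability at most $\ep$. Let $\G$ be the rest of the event in \eqref{eq:dyadic}. Start an independent walk $X$ uniformly in the cube, sum over $z$, and keep the pairs $(X,\eta)$ that meet. Under this measure $\G$ has mass at least $vP(\G)$, and $\mathcal C$ has mass at most $2v$.

Let $p_j(z,y)$ be the restriction of $p^{\mathcal C}(z,y)$ to paths avoiding $X_{<j}$. Discard the pairs with $p_J<\ep p^{\mathcal C}$. For fixed $X$, $\omega'$, $z$ and $y$, the discarded paths have probability less than $\ep p^{\mathcal C}$. If there are any, the paths of $\mathcal C$ that meet $X$ have probability at least $(1-\ep)p^{\mathcal C}$. So we lose at most $4\ep v$. Let $F_j(y)$ be the sum over starting points of the probability of exiting at $y$ while avoiding $X_{<j}$. The remaining pairs satisfy
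\[
F_J(y)\le u\,p(z,y)\le u\ep^{-2}p_J(z,y).
\]
The outer inequality involves no rows on $X_{<J}$. By \eqref{eq:transfer} we may now put both walks in the environment $\omega$, and we let $p$ be its exit kernel.

Discard the $\eta\in\mathcal C$ that visit $\{p(\cdot,y)<\ep p(z,y)\}$ at or after their first meeting with $X$. By the Markov property, summed over $y$, their mass is at most $\ep$ times that of the walks which meet $X$ while their initial segment is in $\mathcal C$. Running $X$ first and using \eqref{eq:transfer}, we see that the latter is at most $2v$.

What is left satisfies $F_J(y)\le u\ep^{-3}p(X_J,y)$. Let $\tau$ be the first $j$ for which $F_j(y)\le u\ep^{-3}p(X_j,y)$. It is a stopping time given $\omega$, and $J\ge\tau$. So the remaining pairs with exit $y$ have mass at most
\[
E[F_\tau(y);\tau<\infty]\le u\ep^{-3}E\,p(X_0,y).
\]
Summing over $y$ gives $vP(\G)\le6\ep v+u\ep^{-3}=7\ep v$. This proves \eqref{eq:dyadic}.

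If $\eta$ starts at distance at least $7R_b$ from the boundary, then $w(\eta)\ge W_b(\eta^b)$. Sum \eqref{eq:dyadic} over $k$, with $ue^{-\Lambda}$ in place of $u$, to get
\[
P\big(W_b(X^b)\ge u,\ S_{b'}\le ue^{-\Lambda}\big)\le Ce^{-\Lambda/4}+Cd\,100^{-\Lambda}.
\]
Since $E[S_a/S_{b'}]\le1$, we have $E\log^+(S_{b'}/S_a)\le\Phi(b')-\Phi(a)+1\le3\Lambda^2$. Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:vol}]
We may assume $\vol A>0$. Having chosen points $z_1,\dots,z_{i-1}$, take $\ell_i$ orthogonal to them with $h_A(\ell_i)=1$. Sample $\pi_i$ conditioned on $\mathcal A\cap\{\ext_{\ell_i}\ge1\}$, and let $z_i$ be a point of $\pi_i$ with $|\ell_i\cdot z_i|\ge1$. The matrix $(\ell_i\cdot z_k)$ is triangular. Hence
\[
\vol A\le2^d/|\det(\ell_1,\dots,\ell_d)|\le2^d|\det(z_1,\dots,z_d)|.
\]
Let $f_i:[0,1]\to\R^d$ interpolate $\pi_i$ linearly from $0$ to $z_i$. The map $(t_i)\mapsto\sum_if_i(t_i)$ induces a map from $\R^d/\Z^d$ to $\R^d/\sum_i\Z z_i$ that is homotopic to the linear isomorphism. It has degree $\pm1$, so it is onto. The image of $[0,1]^d$ therefore has volume at least $|\det(z_1,\dots,z_d)|$. It lies within distance $d/2$ of the $d$-fold sumset $\Pi+\dots+\Pi$, which thus has at least $(2d)^{-d}\vol A$ points. Pl\"unnecke's inequality \cite{Pet} states that this sumset has at most $(\#(F+\Pi)/\#F)^d\,\#F$ points for every finite nonempty $F$.
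\end{proof}

\end{document}
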